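\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\K{\mathbb{K}}
\def\T{\mathbb{T}}
\def\G{\mathcal{G}}
\def\g{\mathfrak{g}}
\def\gab{\mathfrak{g}_{\mathrm{ab}}}
\def\Sim{\mathsf{Sim}}
\def\Hom{\mathrm{Hom}}
\def\Ad{\mathrm{Ad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{On the transverse structures realized by foliations of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the holonomy of a Lie foliation on a closed manifold always contains elements with algebraic similarity ratios, whatever the dimension of the leaves. It follows that some three-dimensional Lie algebras are not the structure algebra of any Riemannian foliation, and that Haefliger's realization problem has a negative answer for pseudo-groups of isometries. Conversely, under a closely related arithmetic condition, satisfied by every algebraic group, any finitely many elements of the transverse group belong to the holonomy of one Lie foliation.
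\end{abstract}

\tableofcontents

\section{Introduction}

A foliation of a closed manifold with a transverse similarity structure is either Riemannian or transversely flat. This theorem is due to Kourganoff \cite{Kou}, and Flamencourt and Zeghib \cite{FZ} reproved it by linearizing the holonomy. It leaves open which transverse structures actually occur. In the flat case, Fried \cite{Fri} settled foliations by points, and most other results concern codimensions one and two (see \cite{FZ}). In the Riemannian case, Molino's theory \cite{Mol} reduces the study of leaf closures to that of Lie foliations. Two realization problems then arise. Which Lie algebras are transverse to a foliation with dense leaves? Which groups of transformations are holonomy groups? For these problems we refer to Haefliger \cite{Hae84,Hae02} and to Ghys's appendix to \cite{Mol}.

Arithmetic restrictions are known when the leaves are special. This is so for flows \cite{Car,GR}, for leaves covered by symmetric spaces of higher rank \cite{Zim}, and for the foliations of locally conformally product manifolds, whose similarity ratios are algebraic units \cite{Fla} (see also \cite{FZ2}). With arbitrary leaves there is much more freedom. Every finitely generated dense subgroup of a nilpotent group is a holonomy group \cite{Hae84}. Meigniez \cite{Mei97} realized the finitely generated subgroups of solvable groups which contain a cocompact polycyclic subgroup, and showed that solvable holonomy groups need not be polycyclic. Hector, Matsumoto and Meigniez \cite{HMM} built non-homogeneous examples for $\widetilde{\mathrm{SL}}_2(\R)$. The general necessary condition is Haefliger's compact generation, and he asked whether it is sufficient. Meigniez \cite{Mei10} found a counterexample on the line, modelled on the Reeb component. To our knowledge the question has remained open for pseudo-groups of isometries, and no Lie algebra was known to be excluded.

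We show that there is an arithmetic obstruction which does not depend on the leaves. It comes from the set of characters of the fundamental group for which the twisted cohomology is non-zero. This set is an algebraic variety defined over $\Q$. We prove that the linear holonomy of a suitable transverse similarity structure has a power which translates one component of this variety onto another. This forces some similarity ratios to be algebraic. We also prove a converse, which shows that for algebraic groups, and in particular for semisimple groups, the holonomy can contain any prescribed elements.

The results are stated in Section~\ref{SectRes}. Section~\ref{SectTw} contains the main analytic argument, and Section~\ref{SectJump} draws its arithmetic consequences. Foliations are constructed in Section~\ref{SectCons}. The proofs are assembled in Section~\ref{SectProofs}, and the counterexample to Haefliger's problem is given in Section~\ref{SectHae}.

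\section{Definitions and results}\label{SectRes}

Manifolds and foliations are smooth. We denote by $\g$ a finite-dimensional real Lie algebra and by $G$ the corresponding simply connected group.

\subsection{Lie foliations}

\begin{definition}
A {\em Lie $\g$-foliation} on a manifold $M$ is a $\g$-valued $1$-form $\Omega$, surjective at each point, such that $d\Omega+\frac12[\Omega,\Omega]=0$. Its leaves are tangent to $\ker\Omega$.
\end{definition}

The {\em development} of a path $c:[0,1]\to M$ is the element $g(1)\in G$, where $g^{-1}\dot g=\Omega(\dot c)$ and $g(0)=1$. The developments of loops at a base point form the {\em holonomy group} $\Gamma\subset G$, and the developments of paths define an equivariant submersion $D:\tilde M\to G$. When $M$ is closed and connected, $D$ is a fibration, and the leaves are dense if and only if $\Gamma$ is dense \cite{Fed,Mol}.

Write $\g'=[\g,\g]$, $\g''=[\g',\g']$ and $\gab=\g/\g'=G/[G,G]$. The {\em weights} of $\g$ are the weights of its radical $\mathfrak r$ in $\g\otimes\C$. They vanish on $\mathfrak r\cap\g'=[\g,\mathfrak r]$, so they are linear maps $\gab\to\C$. We call a weight {\em primitive} if it occurs in $(\g'/\g'')\otimes\C$. When $\g$ is solvable, every non-zero weight is a sum of primitive weights.

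\begin{theorem}\label{Necessary}
Consider a Lie $\g$-foliation on a closed connected manifold, and let $Q$ be the image of its holonomy group in $\gab$. Let $Q_{\mathrm{alg}}$ be the set of $q\in Q$ such that $e^{\chi(q)}$ is algebraic for every primitive weight $\chi$ with $\mathrm{Re}\,\chi\ne0$. Then $Q_{\mathrm{alg}}$ spans $\gab$. If $Q_{\mathrm{alg}}$ is discrete, these algebraic numbers are units.
\end{theorem}

\begin{theorem}\label{Sufficient}
Assume that $\gab$ contains a lattice on which $e^{\chi}$ is an algebraic unit for every weight $\chi$. Then every finite subset of $G$ is contained in the holonomy group of a Lie $\g$-foliation with dense leaves on a closed connected manifold. The assumption holds for the Lie algebra of every real linear algebraic group.
\end{theorem}

In particular, for a non-compact semisimple group the holonomy can have transcendental traces. So the arithmeticity theorem of \cite{Zim} fails without a hypothesis on the leaves. For solvable groups, Theorem~\ref{Sufficient} is close to the results of \cite{Mei97}.

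\subsection{Structure algebras of Riemannian foliations}

Lift a Riemannian foliation of a closed connected manifold to its transverse orthonormal frame bundle. The closure of a lifted leaf is a closed manifold carrying a Lie $\g$-foliation with dense leaves, and $\g$ is called the {\em structure algebra} \cite{Mol}. Thus $\g$ is a structure algebra if and only if some closed connected manifold carries a Lie $\g$-foliation with dense leaves.

\begin{theorem}\label{Algebras}
Let $\g$ be solvable, with $\dim\gab=1$ and with no non-zero purely imaginary weight. Let $\theta_1,\dots,\theta_n$ be the eigenvalues of $\mathrm{ad}\,x$ for some $x\notin\g'$, and let $d$ be the dimension of their span over $\Q$.
\begin{enumerate}
\item If $\g$ is a structure algebra, there is a real number $s\ne0$ such that all the $e^{s\theta_j}$ are algebraic.
\item If $d\ne2$, then $\g$ is a structure algebra if and only if there is a real number $s\neq0$ such that all the $e^{s\theta_j}$ are algebraic units. The same is true for $d=2$ if the four exponentials conjecture holds.
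\item For real $\theta\ne 0$, let $\g_\theta$ be defined by $[x,y]=y$, $[x,z]=\theta z$, $[y,z]=0$. Only countably many $\g_\theta$ are structure algebras, and $\g_\theta$ is not one when $\theta$ is algebraic and irrational.
\end{enumerate}
\end{theorem}

\subsection{Haefliger's realization problem}

A pseudo-group is {\em compactly generated} \cite{Hae02} if there is a relatively compact open set $O$ meeting every orbit, such that the induced pseudo-group on $O$ is generated by finitely many elements, each of which extends, within the pseudo-group, to a neighbourhood of the closure of its domain. The holonomy pseudo-group of a foliation on a closed manifold is compactly generated.

The group of maps $y\mapsto ay+b$, with $a>0$, acts simply transitively and isometrically on the hyperbolic plane.

\begin{theorem}\label{Haefliger}
Let $t>1$ be transcendental, and let $\Gamma$ be the group generated by
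\[
y\mapsto ty,\qquad y\mapsto(1+t)y,\qquad y\mapsto y+1 .
\]
The pseudo-group of isometries of the hyperbolic plane defined by $\Gamma$ is compactly generated and has dense orbits. It is not equivalent to the holonomy pseudo-group of any foliation on a closed manifold.
\end{theorem}

\subsection{Transverse similarity structures}

Consider a foliation transversely modelled on $(\Sim(\R^q),\R^q)$. The logarithm of the ratio of the holonomy defines its {\em Lee class} in $H^1(M,\R)$. We call the structure {\em uniform} if this class is represented by a closed form whose restriction to the leaves has no zero.

\begin{theorem}\label{Similarity}
\begin{enumerate}
\item The holonomy group of a uniform structure of codimension $q\le2$ on a closed manifold contains a similarity whose ratio is algebraic and different from $1$.
\item For every $q$, any finite set of orientation-preserving similarities of $\R^q$ is contained in the holonomy group of a uniform structure on a closed connected manifold, whose developing map is a fibration onto $\R^q$.
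\end{enumerate}
\end{theorem}

Uniformity is needed in (1), as is shown by the foliation by parallel lines of $(\R^2\setminus\{0\})/\langle t\rangle$ with $t$ transcendental.

\begin{remark}
Theorems~\ref{Necessary} and~\ref{Sufficient} do not decide every Lie algebra. The first gives algebraic numbers where the second asks for units. The first is also silent about purely imaginary weights, and about weights which occur only in modules where a Levi factor acts non-trivially.
\end{remark}

\section{Twisted cohomology}\label{SectTw}

In this section and the next one, $M$ is closed, connected and oriented. For a closed complex $1$-form $\beta$ we put $d_\beta=d+\beta\wedge{}$, and we denote by $H(\beta)$ the total cohomology of $d_\beta$. By Poincar\'e duality, $H(\beta)$ is dual to $H(-\beta)$.

\subsection{A vanishing estimate}

We need a leafwise form of a vanishing principle that goes back to Witten \cite{Wit}. Let $N$ be a closed oriented manifold, and let $\G$ be the foliation defined by $p\ge0$ pointwise independent closed real $1$-forms, with exterior product $\Theta$. We endow complex differential forms along $\G$ with a uniform norm and with the pairing
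\[
\langle u,v\rangle=\int_N\Theta\wedge u\wedge v .
\]
If $b$ is a leafwise closed $1$-form, then $d_b^2=0$ on leafwise forms. Since $\Theta$ is closed, Stokes' formula gives $\langle d_bu,v\rangle=\pm\langle u,d_{-b}v\rangle$.

\begin{lemma}\label{Witten}
Let $\beta,\eta$ be leafwise closed complex $1$-forms, and let $Y$ be a real vector field tangent to $\G$ with $\eta(Y)=1$. There are $r_0,C>0$ such that, for $r\ge r_0$ and $b=\beta+r\eta$,
\[
|\langle u,v\rangle|\le C\big(\|d_bu\|\,\|v\|+\|u\|\,\|d_{-b}v\|\big).
\]
\end{lemma}

\begin{proof}
The operator $L=d_b\iota_Y+\iota_Yd_b=\mathcal L_Y+\beta(Y)+r$ commutes with $d_b$. If $\phi$ is the flow of $Y$, the solution of $\partial_\tau u_\tau=-Lu_\tau$ with $u_0=u$ is
\[
u_\tau=\exp\Big(-r\tau-\int_0^\tau\beta(Y)\circ\phi_{-\sigma}\,d\sigma\Big)\,\phi_{-\tau}^*u .
\]
By compactness, $\|u_\tau\|\le Ce^{-\tau}\|u\|$ for $\tau\ge0$ when $r$ is large. Moreover $d_bu_\tau=(d_bu)_\tau$. Therefore
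\[
\langle u,v\rangle=\int_0^\infty\langle Lu_\tau,v\rangle\,d\tau
=\int_0^\infty\Big(\langle\iota_Y(d_bu)_\tau,v\rangle\pm\langle\iota_Yu_\tau,d_{-b}v\rangle\Big)d\tau ,
\]
and the estimate follows.
\end{proof}

Taking $p=0$ and using Poincar\'e duality, we recover a classical fact:
\begin{equation}\label{Novikov}
H(\beta+sb)=0\ \text{ for large } s,\ \text{ if $b$ is a closed real $1$-form without zeros.}
\end{equation}

\subsection{Similarity pairs}

\begin{definition}
Let $\K=\R$ or $\C$. A {\em similarity pair} on $M$ is a pair $(\alpha,\omega)$ of $\K$-valued $1$-forms such that
\[
d\alpha=0,\qquad d\omega+\alpha\wedge\omega=0,
\]
and such that $(\mathrm{Re}\,\alpha,\omega):T_xM\to\R\times\K$ is onto for every $x$.
\end{definition}

\begin{proposition}\label{Resonance}
Let $(\alpha,\omega)$ be a similarity pair and $\beta$ a closed complex $1$-form. If $H(\beta)\ne0$, then $H(\beta+m\alpha)\ne0$ for some integer $m\ne0$.
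\end{proposition}

\begin{proof}
Assume that $H(\beta)\ne0$ and that $H(\beta+m\alpha)=0$ for all $m\ne0$. Put $a=\mathrm{Re}\,\alpha$. We construct two forms which are almost closed for the perturbed differentials and which have a non-zero pairing, and we contradict Lemma~\ref{Witten}.

\smallskip
{\em Step 1: the leading terms.} Let $\mathcal P$ be the space of polynomials in a variable $t$ whose coefficients are complex differential forms on $M$. For $m\in\Z$, define a differential on $\mathcal P$ by
\[
D_m=d_{\beta+m\alpha}+a\wedge\partial_t .
\]
Filtering by the degree in $t$ shows that $D_m$ is acyclic for $m\ne0$.

We claim that $H(\mathcal P,D_0)$ is finite-dimensional. A triangulation of $M$ gives a finite complex of finite-dimensional spaces, whose differential is an entire function of $s\in\C$, and which computes $H(\beta+sa)$. By de Rham's theorem, $H(\mathcal P,D_0)$ is computed by tensoring this complex with $\C[t]$ and substituting $\partial_t$ for $s$. By \eqref{Novikov} the complex is exact for some value of $s$, so it is exact over $\C((s))$. Over the principal ideal domain $\C[[s]]$ it is therefore a direct sum of complexes $s^j:\C[[s]]\to\C[[s]]$. Since $\partial_t^j$ is onto on $\C[t]$ and has finite-dimensional kernel, the claim follows.

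The map $\partial_t$ is a surjective endomorphism of $(\mathcal P,D_0)$, and its kernel is the complex of $d_\beta$. The connecting map of the resulting long exact sequence sends $[c]$ to $[a\wedge c(0)]$, because $D_0\int_0^tc=a\wedge c(0)$ when $D_0c=0$. As $H(\beta)\ne0$, the space $H(\mathcal P,D_0)$ is non-zero. The map $\partial_t$ is nilpotent on it, hence not onto. So the connecting map is non-zero. By Poincar\'e duality there are $c_0\in\mathcal P$ and a form $e_0$, each of pure degree, such that
\begin{equation}\label{Leading}
D_0c_0=0,\qquad d_{-\beta}e_0=0,\qquad\int_Ma\wedge c_0(0)\wedge e_0\ne0 .
\end{equation}

\smallskip
{\em Step 2: the higher terms.} The equation $d\omega=-\alpha\wedge\omega$ gives
\[
D_{m+1}(\omega\wedge c)=-\omega\wedge D_mc .
\]
Since $\omega\wedge\omega=0$ and $D_{m+1}$ is acyclic for $m\ge0$, we can solve inductively
\[
D_{m+1}c_{m+1}=-\omega\wedge c_m\qquad(m\ge0).
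\]
For $m\ge1$, the space $H(-\beta+m\alpha)$ is dual to $H(\beta-m\alpha)=0$. So in the same way we can solve
\[
d_{-\beta+(m+1)\alpha}\,e_{m+1}=\omega\wedge e_m\qquad(m\ge0).
\]

\smallskip
{\em Step 3: almost closed leafwise forms.} If $\K=\R$, put $N=M$, $z=1$, $\zeta=0$ and $\Theta=a$. If $\K=\C$, put $N=M\times S^1$, let $z=e^{i\vartheta}$ be the coordinate on $S^1$, and put $\zeta=d\vartheta-\mathrm{Im}\,\alpha$ and $\Theta=a\wedge\zeta$. Let $\G$ be the foliation defined by the factors of $\Theta$, and let $\eta=z\omega$. In both cases
\[
d\eta=(i\zeta-a)\wedge\eta ,
\]
and along $\G$ we have $a=0$, $dz=z\alpha$ and $d\eta=0$. Fix an integer $l$. For $0<r\le1$ put $b_r=\beta+r\eta$ and
\[
u_r=\sum_{m=0}^l(rz)^m\,c_m(\log r),\qquad v_r=\sum_{m=0}^l(rz)^m\,e_m .
\]
By Step 2, we have along $\G$
\begin{equation}\label{Almost}
d_{b_r}u_r=(rz)^{l+1}\,\omega\wedge c_l(\log r),\qquad d_{-b_r}v_r=-(rz)^{l+1}\,\omega\wedge e_l .
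\end{equation}
On the other hand, for a constant $\kappa\ne0$,
\[
\langle u_r,v_r\rangle=\kappa\int_Ma\wedge c_0(\log r)\wedge e_0+O(r^{1/2}).
\]
By \eqref{Leading} the integral is a non-zero polynomial in $\log r$. Hence $\langle u_r,v_r\rangle$ does not tend to $0$ as $r\to0$.

\smallskip
{\em Step 4: rescaling.} By the surjectivity assumption, there are real vector fields $X$ and $Y$ on $N$ with
\[
a(X)=1,\quad\zeta(X)=\eta(X)=0,\qquad\eta(Y)=1,\quad a(Y)=\zeta(Y)=0 .
\]
Let $r_0\geq 1$ be given by Lemma~\ref{Witten}, and let $\psi$ be the flow of $X$. This flow preserves $a$ and $\zeta$, hence $\G$ and the pairing. Moreover
\[
\psi_s^*\eta=e^{-s}\eta,\qquad\psi_s^*\beta=\beta+dh_s,\qquad\text{where } h_s=\int_0^s\beta(X)\circ\psi_\sigma\,d\sigma .
\]
Take $s=\log(r/r_0)$. Then $u\mapsto e^{h_s}\psi_s^*u$ intertwines $d_{b_r}$ with $d_{b_{r_0}}$, and $v\mapsto e^{-h_s}\psi_s^*v$ intertwines $d_{-b_r}$ with $d_{-b_{r_0}}$. Together these maps preserve the pairing, and each multiplies norms by at most $Ce^{C|s|}$. Lemma~\ref{Witten}, applied at $r_0$, therefore gives constants $C$ and $A$ such that, for all $u,v$ and $0<r\le1$,
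\[
|\langle u,v\rangle|\le Cr^{-A}\big(\|d_{b_r}u\|\,\|v\|+\|u\|\,\|d_{-b_r}v\|\big).
\]
The exponent $A$ does not depend on $l$. Choose $l\ge A$. By \eqref{Almost} we get $\langle u_r,v_r\rangle\to0$, which contradicts Step 3.
\end{proof}

\section{The jump locus}\label{SectJump}

Let $Q$ be a free abelian quotient of $\pi_1(M)$, and let $\T=\Hom(Q,\C^*)$. We identify the class of a closed form whose periods factor through $Q$ with a homomorphism $Q\to\C$. The {\em jump locus} is
\[
V=\{\,e^{\beta}\in\T\ :\ H(\beta)\ne0\,\}.
\]
It is the set where a finite complex over $\Z[Q]$ fails to be exact. So it is a subvariety of $\T$ defined over $\Q$, and it contains $1$. Relations between such loci and non-singular closed forms are studied in \cite{PS}.

\begin{proposition}\label{Arithmetic}
Let $b_1,\dots,b_k$ be pointwise independent closed real $1$-forms, and let $(\alpha_j,\omega_j)$ be finitely many similarity pairs. Assume that the periods of all the $b_i$ and $\alpha_j$ factor through $Q$. Then there is a subgroup $Q_0\subset Q$ with the following properties.
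\begin{enumerate}
\item No non-trivial real linear combination of the $b_i$ vanishes on $Q_0$.
\item The numbers $e^{\alpha_j(q)}$, for $q\in Q_0$, are algebraic.
\item If $Q_0$ has rank $k$, these numbers are units.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z$ be an irreducible component of $V$ of maximal dimension, and let $T=\{\tau\in\T:\tau Z=Z\}$. This is an algebraic subgroup, so $T=\Hom(Q/Q_0,\C^*)$ for some subgroup $Q_0\subset Q$.

Suppose that a non-trivial combination $b$ of the $b_i$ vanishes on $Q_0$, and take $e^\beta\in Z$. Then $e^{sb}\in T$, so $H(\beta+sb)\ne0$ for all $s$. This contradicts \eqref{Novikov} and proves (1).

Let $\lambda=e^{\alpha_j}\in\T$. By Proposition~\ref{Resonance}, $Z$ is covered by the countably many closed sets $\lambda^{-m}V$ with $m\ne0$. Being irreducible, it lies in one of them. By the maximality of its dimension, $Z'=\lambda^mZ$ is again a component of $V$. Both $Z$ and $Z'$ are defined over $\bar\Q$. Hence so is the non-empty variety
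\[
\{\nu\in\T:\nu Z=Z'\}=\lambda^mT ,
\]
which therefore has a point $\nu$ over $\bar\Q$. For $q\in Q_0$ we get $\lambda(q)^m=\nu(q)\in\bar\Q$. This proves (2).

Assume now that $Q_0$ has rank $k$. As in \cite{Tis}, perturb the $b_i$ to closed forms whose classes lie in $\Hom(Q,\Q)$. If the perturbation is small, these forms are still pointwise independent, and still independent on $Q_0$. Suitable multiples of them define a fibration $M\to(S^1)^k$, with compact fibre $F$. Let $\T'\subset\T$ be the subtorus of characters pulled back from the base. It maps onto $\Hom(Q_0,\C^*)$, so it meets every coset of $T$.

By the Leray spectral sequence, a point of $V\cap\T'$ comes from a joint eigenvalue of the monodromy action of $\Z^k$ on $H^*(F,\C)$, or from its inverse. The monodromy preserves the integral cohomology, so such a character takes its values in the algebraic units. Choose $\mu\in Z\cap\T'$, and then $\mu'\in\mu\lambda^mT\cap\T'\subset Z'$. For $q\in Q_0$, the number $\lambda(q)^m=\mu'(q)/\mu(q)$ is a unit. This proves (3).
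\end{proof}

\section{Construction of Lie foliations}\label{SectCons}

From now on, Lie foliations live on closed connected manifolds unless otherwise stated. A map $f:(M,\Omega)\to(M',\Omega')$ is {\em foliated} if $f^*\Omega'=\Omega$. Foliated maps preserve developments. We use repeatedly that a vector field tangent to $\ker\Omega$ preserves $\Omega$, by Cartan's formula.

\subsection{Chains and surgery}

Let $\mathcal C$ be a family of Lie $\g$-foliations. A {\em chain} in $\mathcal C$ is a finite sequence of paths in members of $\mathcal C$, such that the end of each path and the origin of the next one correspond under a foliated map, in one direction or the other. Its development is the product of the developments of its paths. The developments of the chains which start and end at a given point form a subgroup $\mathcal S\subset G$. We say that $\mathcal C$ is {\em full} if $\mathcal S=G$ for some base point.

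Surgery along closed transversals was used in \cite{Mei97,HMM}. We need it in the following form.

\begin{proposition}\label{Surgery}
If there is a full family, then every finite subset of $G$ is contained in the holonomy group of a single Lie $\g$-foliation.
\end{proposition}

\begin{proof}
Let $f_0,f_1:N\to M$ be foliated maps, where $M$ may have finitely many components, of various dimensions, and let $x\in N$. We construct a foliated map $j:M\to M'$ such that $jf_0(x)$ and $jf_1(x)$ lie on the same leaf.

Choose a vector bundle $E=E'\oplus\R^l$ over $M$, with $l$ large, such that $TM\oplus E$ is trivial and has the same rank over all components. Let $W$ be its fibrewise one-point compactification, with the pulled-back form, and let $j$ be the zero section. The manifold $W$ is stably parallelizable. Let $e_0,e_1:N\to\R^l\setminus\{0\}$ be embeddings with disjoint images. The maps $(f_i,e_i):N\to E\subset W$ are disjoint foliated embeddings which avoid $j(M)$. Their normal bundles are stably isomorphic and have rank greater than $\dim N$, so they are isomorphic.

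These embeddings are transverse to the leaves, so they have tubular neighbourhoods whose fibres lie in leaves. On these neighbourhoods the form is pulled back from $N$. Remove the two open tubes and identify their boundaries through the isomorphism of normal bundles. The result is a closed manifold $M'$ with a Lie $\g$-foliation, and $j$ is a foliated map into it. A leaf of $W$ stays connected when the tubes are removed, since their cores have codimension at least $2$ in it. Hence $jf_0(x)$ and $jf_1(x)$ lie on the leaf of $M'$ which contains the boundary sphere over $x$.

Now take closed chains whose developments are the given elements of $G$. Start with the disjoint union of the manifolds which occur in them, and apply the construction successively to each junction. The ends of consecutive paths are then joined by paths inside leaves, which have trivial development. So the chains become loops in one component of the final manifold, with the same developments.
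\end{proof}

\subsection{Nilpotent extensions}

Let $\mathsf V$ be a finite-dimensional representation of $G$. We call a Lie foliation {\em integral on $\mathsf V$} if the subring of $\mathrm{End}(\mathsf V)$ generated by its holonomy group is finitely generated as an abelian group.

This holds if the holonomy group is triangular over $\C$, with algebraic units on the diagonal. Indeed, take a finite symmetric generating set, and let $\mathcal O$ be the ring generated by the diagonal entries of its elements. It is finitely generated as an abelian group. All entries of all products lie in the $\mathcal O$-span of the monomials of degree less than $\dim\mathsf V$ in the other entries of the generators.

If $\Delta$ is a finitely generated subgroup of a simply connected nilpotent group $U$, we denote by $\hat\Delta$ its Malcev completion, in which $\Delta$ is a cocompact lattice \cite[Chapter II]{Rag}. The inclusion extends to a homomorphism $p:\hat\Delta\to U$, which is onto when $\Delta$ is cocompact in $U$. In that case $\Delta\backslash\hat\Delta$ carries a Lie $\mathfrak u$-foliation with holonomy group $\Delta$.

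Let $G=L\ltimes U$, and let $M$ carry a Lie $\mathfrak l$-foliation, with developing map $D$ based at $x$. Let $\Delta\subset U$ be a finitely generated cocompact subgroup normalized by the holonomy group. Then $\pi_1(M,x)$ acts on $\hat\Delta$, and the submersion $(w,y)\mapsto p(w)D(y)$ defines a Lie $\g$-foliation on the closed manifold
\[
E(M,\Delta)=(\Delta\rtimes\pi_1(M,x))\backslash(\hat\Delta\times\tilde M).
\]
This is a bundle over $M$, with a zero section $w=1$. Moving the base point along a path with development $g$ replaces $\Delta$ by $g^{-1}\Delta g$, and does not change $E(M,\Delta)$.

\begin{lemma}\label{Extension}
If $L$ has a full family of foliations which are integral on $\mathfrak u$, then the associated foliations $E(M,\Delta)$ form a full family for $G$.
\end{lemma}

\begin{proof}
By integrality, every finite subset of $\mathfrak u$ lies in a finitely generated subgroup $\Xi$ which spans $\mathfrak u$ and is invariant under the holonomy. By the Campbell--Hausdorff formula, the logarithms of the elements of the group generated by $\exp\Xi$ lie in a finitely generated subgroup of $\mathfrak u$. So this group is finitely generated. Thus every finite subset of $U$ lies in an admissible $\Delta$, and any two admissible subgroups lie in a third.

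A foliated map $M\to M'$ and an inclusion $\Delta\subset\Delta'$ at corresponding base points induce a foliated map $E(M,\Delta)\to E(M',\Delta')$ which respects the zero sections. Enlarging $\Delta$ when necessary, we can therefore lift every closed chain for $L$ along the zero sections, with the same development. Finally, every $u\in U$ is the development of a loop in a fibre of some $E(M,\Delta)$.
\end{proof}

\begin{lemma}\label{Nilpotent}
Let $C$ be a simply connected nilpotent group, and let $C_0$ be a cocompact subgroup containing $[C,C]$. The foliations $\Lambda\backslash\hat\Lambda$, where $\Lambda\subset C_0$ is finitely generated and cocompact, form a full family for $C$.
\end{lemma}

\begin{proof}
Such a group $\Lambda$ exists: it suffices that its image span $C/[C,C]$. Given $c\in C$, let $\Lambda'\subset C_0$ be generated by $\Lambda$ and $c\Lambda c^{-1}$. Choose $\hat c\in\hat\Lambda'$ with $p(\hat c)=c$. Let $\iota,\kappa:\hat\Lambda\to\hat\Lambda'$ extend the inclusion and the conjugation by $c$. Both $w\mapsto\iota(w)$ and $w\mapsto\kappa(w)\hat c$ induce foliated maps $\Lambda\backslash\hat\Lambda\to\Lambda'\backslash\hat\Lambda'$. Together with a path from $1$ to $\hat c$, they form a closed chain with development $c$.
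\end{proof}

\subsection{Semisimple groups}

The idea is to use the cusps of arithmetic quotients to connect foliations whose holonomy groups lie in different minimal parabolic subgroups.

\begin{proposition}\label{Semisimple}
Let $S$ be a simply connected semisimple Lie group and $\mathsf V$ a representation of $S$. There is a full family of Lie $\mathfrak s$-foliations which are integral on $\mathsf V$.
\end{proposition}

\begin{proof}
The simply connected algebraic group $\mathbf S$ with Lie algebra $\mathfrak s$, together with a maximal $\R$-split torus $\mathbf A$, can be defined over a number field $k\subset\R$, with $\mathbf A$ split over $k$. We take $k\ne\Q$, so that $k_\infty=k\otimes\R=\R\times k'$ with $k'\ne0$. The representation $\mathsf V$ factors through $\mathbf S(\R)$. Let $\mathbf P\supset\mathbf A$ be a minimal parabolic $k$-subgroup, with unipotent radical $\mathbf N$ and real Lie algebra $\mathfrak p=\mathfrak m\oplus\mathfrak a\oplus\mathfrak n$. Let $K\subset\mathbf S(\R)$ be a compact connected subgroup with $\mathfrak s=\mathfrak k\oplus\mathfrak a\oplus\mathfrak n$.

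It suffices to use Lie foliations $(M,\Omega)$ for subalgebras of $\mathfrak s$ containing $\mathfrak a\oplus\mathfrak n$, and maps preserving the $\mathfrak s$-valued forms. Indeed, such a foliation induces the Lie $\mathfrak s$-foliation
\[
\big(M\times K,\ \Ad(g)^{-1}\Omega+g^{-1}dg\big),\qquad g\in K .
\]
This construction is functorial, it preserves the developments of paths in $M\times\{1\}$, and it does not change the image of the holonomy group in $\mathbf S(\R)$.

Fix a neat arithmetic subgroup $\Gamma\subset\mathbf S(k)$. Let $\mathbf H$ be one of $\mathbf A$, $\mathbf A\mathbf N$ or a parabolic $k$-subgroup. Let $H^1$ be the identity component of the subgroup of $\mathbf H(k_\infty)$ on which all $k$-characters have norm $\pm1$, and put $\Gamma_H=\Gamma\cap H^1$. Since $k'\ne0$, the first projection $H^1\to\mathbf H(\R)^0$ is onto. So the first component of the Maurer--Cartan form is a Lie $\mathfrak h$-foliation on the manifold $X_H=\Gamma_H\backslash H^1$, which may be non-compact. It is integral on $\mathsf V$, because $\Gamma$ is arithmetic.

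\smallskip
{\em The minimal parabolic subgroup.} By Dirichlet's unit theorem, $X_A$ is a compact torus. Let $K_0\subset\mathbf S(\R)$ be the compact connected group with Lie algebra $\mathfrak m$. Left translations are foliated maps of $K_0\times X_A$, so this manifold alone is a full family for $\mathfrak m\oplus\mathfrak a$. It is integral on $\mathfrak n$. By Lemma~\ref{Extension}, the foliations $E(K_0\times X_A,\Delta)$ form a full family for $\mathfrak p$. They are integral on $\mathsf V$, since their holonomy groups act triangularly, with units on the diagonal.

Let $\Gamma_N=\Gamma\cap\mathbf N(k)$, whose Malcev completion is $\mathbf N(k_\infty)$. The closed manifold
\[
B=E(X_A,\Gamma_N)=(\Gamma_N\rtimes\Gamma_A)\backslash(\mathbf N(k_\infty)\rtimes A^1)
\]
maps into $E(K_0\times X_A,\Gamma_N)$. We take the base point at the identity of $B$. Then $\mathcal S$ contains the connected subgroup of $S$ with Lie algebra $\mathfrak p$.

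\smallskip
{\em The simple roots.} For a simple root $\alpha$ of $\mathbf A$, let $\mathbf H\supset\mathbf P$ be the corresponding parabolic subgroup of semisimple rank one, with real Lie algebra $\mathfrak p_\alpha$. Let $\mathbf J$ be the quotient of $\mathbf H$ by its radical. Then $X_H$ fibres, with compact fibres, over an arithmetic quotient of $\mathbf J(k_\infty)^0$.

We use reduction theory in rank one \cite[\S17]{Bor}. This quotient is the union of a compact set and of finitely many disjoint cusps. It carries a smooth proper function $h\ge0$ which, in each cusp, is the logarithm of the norm of a non-trivial character of a proper parabolic $k$-subgroup, evaluated on the parabolic component in an Iwasawa decomposition. This logarithm is a sum over the archimedean places, and no summand has a critical point. The leaves of $X_H$ project onto the orbits of $\mathbf J(k')^0$. Hence, outside a compact set, the pull-back of $h$ has no critical point along the leaves.

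Choose $\gamma_\alpha\in\Gamma_H$ outside $\mathbf P$, for instance in the root group of $-\alpha$. For large $T$, one component $Y$ of $\{h\le T\}\subset X_H$ contains the image of the natural map $B\to X_H$, and a loop with holonomy $\gamma_\alpha$. It is compact and its boundary is transverse to the leaves. Using a collar tangent to the leaves, we obtain on the double of $Y$ a Lie $\mathfrak p_\alpha$-foliation with the same holonomy group as $Y$. It receives a map from $B$. We add it to our family, so that $\mathcal S$ contains a lift of $\gamma_\alpha$.

\smallskip
{\em Conclusion.} Let $\mathfrak v$ be the span of the $X\in\mathfrak s$ with $\exp(\R X)\subset\mathcal S$. It is invariant under $\Ad(\mathcal S)$, so it is a subalgebra. It contains $\mathfrak p$, so it is a standard parabolic subalgebra. It also contains $\Ad(\gamma_\alpha)\mathfrak p$, which lies in $\mathfrak p_\alpha$ and is different from $\mathfrak p$. Hence it contains every $\mathfrak p_\alpha$, and $\mathfrak v=\mathfrak s$. Thus $\mathcal S$ contains a neighbourhood of the identity, and $\mathcal S=S$.
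\end{proof}

\section{Proofs of Theorems \ref{Necessary}, \ref{Sufficient}, \ref{Algebras}, \ref{Similarity}}\label{SectProofs}

\subsection{Proof of Theorem~\ref{Necessary}}

Passing to the orientation cover replaces $Q$ by a subgroup of finite index, so we may assume that $M$ is oriented. The components $b_1,\dots,b_k$ of the projection of $\Omega$ to $\gab$ are closed and pointwise independent. Their periods define the inclusion $Q\subset\gab$.

Let $\chi$ be a primitive weight with $\mathrm{Re}\,\chi\ne0$. Let $\K=\R$ if $\chi$ is real, and $\K=\C$ otherwise. There is a non-zero real-linear map $\ell_0:\g'\to\K$ with
\[
\ell_0([x,y])=\chi(x)\ell_0(y)\qquad(x\in\g,\ y\in\g').
\]
Its image is stable under multiplication by the values of $\chi$, so it is onto. Choose $x_0$ with $\chi(x_0)\ne0$, and extend $\ell_0$ to $\g$ by $\ell(y)=\ell_0([x_0,y])/\chi(x_0)$. The Jacobi identity gives
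\[
\ell([x,y])=\chi(x)\ell(y)-\chi(y)\ell(x)\qquad(x,y\in\g).
\]
Since $\chi$ vanishes on $\g'$, the map $(\mathrm{Re}\,\chi,\ell):\g\to\R\times\K$ is onto. Hence $(\chi\circ\Omega,\ell\circ\Omega)$ is a similarity pair.

Apply Proposition~\ref{Arithmetic} to all these pairs. The resulting group $Q_0$ spans $\gab$ and is contained in $Q_{\mathrm{alg}}$. If $Q_{\mathrm{alg}}$ is discrete, then $Q_0$ has rank $k$ and has finite index in $Q_{\mathrm{alg}}$. The last assertion follows, since a root of a unit is a unit. \qed

\subsection{Proof of Theorem~\ref{Sufficient}}

Let $\g=\mathfrak s\ltimes\mathfrak r$ be a Levi decomposition, and let $\mathfrak u=[\g,\mathfrak r]$. This is a nilpotent ideal, and $\mathfrak r/\mathfrak u=\gab$. The centralizer of $\mathfrak s$ in $\mathfrak r$ maps onto $\gab$ by complete reducibility. So does any Cartan subalgebra $\mathfrak c$ of this centralizer, because $\gab$ is abelian. Therefore $G$ is a quotient of the simply connected group
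\[
\hat G=(S\times C)\ltimes U ,
\]
where $C$ is nilpotent.

Let $C_0\subset C$ be the preimage of the given lattice of $\gab$. By Lie's theorem and our assumption, $C_0$ acts triangularly on $\mathfrak u\otimes\C$, with units on the diagonal. Lemma~\ref{Nilpotent} thus gives a full family for $C$ which is integral on $\mathfrak u$. Proposition~\ref{Semisimple} gives one for $S$. The products of their members form a full family for $S\times C$. They are integral on $\mathfrak u$, because the actions of $S$ and $C$ commute. By Lemma~\ref{Extension} there is a full family for $\hat G$. Composing the forms with the projection onto $\g$ gives a full family for $G$.

Add to the given finite set finitely many elements which generate a dense subgroup of $G$. Proposition~\ref{Surgery} then gives the required foliation.

Finally, let $\g$ be the Lie algebra of a real linear algebraic group. Its radical is the sum of the Lie algebra of the unipotent radical, on which the weights vanish, and of the Lie algebra of a torus. The latter is spanned by elements on which all weights are integers, and by elements on which all weights lie in $i\Z$. Multiply the first ones by $\log(1+\sqrt2)$ and the second ones by $2\pi$. A basis of $\gab$ chosen among the images of all these elements generates a suitable lattice. \qed

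\subsection{Proof of Theorem~\ref{Algebras}}

Identify $\gab$ with $\R$ by means of $x$. Every non-zero weight is a sum of primitive weights with non-zero real part. Hence all the $e^{s\theta_j}$ are algebraic for $s\in Q_{\mathrm{alg}}$, and (1) follows from Theorem~\ref{Necessary}.

In (2), the condition is sufficient by Theorem~\ref{Sufficient}. If $d\le1$, the $\theta_j$ are real, because they are stable under conjugation and none is purely imaginary and non-zero. They are also commensurable, so the condition always holds.

The six exponentials theorem \cite{Wal} states that if $s_1,s_2$ are linearly independent over $\Q$, and if $y_1,y_2,y_3$ are too, then some $e^{s_iy_j}$ is transcendental. The four exponentials conjecture is the same statement with two numbers $y_j$. So for $d\ge3$, and for $d=2$ under the conjecture, $Q_{\mathrm{alg}}$ has rank one. It is then discrete, and Theorem~\ref{Necessary} gives units.

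If $\g_\theta$ is a structure algebra, then (1) gives $s\ne0$ with $e^s$ and $e^{s\theta}$ algebraic. So $\theta$ is a quotient of logarithms of positive algebraic numbers. There are countably many such quotients, and by the Gelfond--Schneider theorem \cite{Wal} each is rational or transcendental. This proves (3). \qed

\subsection{Proof of Theorem~\ref{Similarity}}

For (1), identify $\R^q$ with $\K$. After passing to a finite cover, we may assume that $M$ is connected and oriented, and that the linear holonomy is a character $\lambda:\pi_1(M)\to\K^*$ with torsion-free image, positive if $\K=\R$. Then $\lambda=e^{\alpha}$ for a closed $\K$-valued form $\alpha$. By uniformity, we can choose $\alpha$ so that $a=\mathrm{Re}\,\alpha$ has no zero along the leaves.

Let $f$ be a primitive of $\alpha$ on $\tilde M$, and let $D:\tilde M\to\K$ be the developing map. The form $\omega=e^{-f}dD$ descends to $M$, and $(\alpha,\omega)$ is a similarity pair. Apply Proposition~\ref{Arithmetic} with $Q=H_1(M,\Z)/\mathrm{torsion}$, $k=1$ and $b_1=a$. We obtain a loop $\gamma$ with $a(\gamma)\ne0$ and $\lambda(\gamma)$ algebraic. Its ratio $|\lambda(\gamma)|=e^{a(\gamma)}$ is algebraic and different from $1$.

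For (2), apply Theorem~\ref{Sufficient} to the Lie algebra of the algebraic group $\Sim(\R^q)$. Compose the developing map with the orbit map $G\to\R^q$. The result is an equivariant fibration, and it defines the required foliation. The dilation component of $\Omega$ represents the Lee class and has no zero along the new leaves. \qed

\section{A compactly generated pseudo-group which is not realizable}\label{SectHae}

We now prove Theorem~\ref{Haefliger}. Let $G$ be the group of maps $y\mapsto ay+b$ with $a>0$. We identify it with the hyperbolic plane, on which it acts by left translations. Put $u=1+t$. Let $Q\subset\R_{>0}$ be the multiplicative group generated by $t$ and $u$, and let $A\subset\R$ be the additive group generated by $Q$. Then
\[
\Gamma=\{y\mapsto qy+c\ :\ q\in Q,\ c\in A\}.
\]
This is Baumslag's group \cite{Bau}. Since $t$ is transcendental, $t^iu^j$ is algebraic only for $i=j=0$. In particular $Q$ has rank two, and $\Gamma$ is dense in $G$.

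\subsection{Compact generation}

The argument is of the kind introduced by Bieri and Strebel \cite{BS}. Let $O\subset G$ be a non-empty relatively compact open set. It meets every orbit. Choose $L\ge\log u$ such that $|\log q|\le L$ and $|c|\le e^L$ whenever the element $y\mapsto qy+c$ of $\Gamma$ maps a point of $O$ into $O$. Put
\[
\Sigma=\{q\in Q:|\log q|\le L\}.
\]

First, $\Sigma$ generates $A$ additively. Indeed, the identity $q=q/u+qt/u$ expresses an element above $\Sigma$ through smaller ones, and $q=qu-qt$ expresses an element below $\Sigma$ through larger ones. In each step the logarithm changes by at most $\log u$ and by at least a fixed positive amount. So the process ends in $\Sigma$.

We use twice the following observation. If finitely many real numbers and their sum all lie in $[-R,R]$, then they can be ordered so that all partial sums lie in $[-R,R]$. It suffices to choose at each step a term of sign opposite to the current sum, as long as there is one.

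Hence each $q\in\Sigma$ is a product of factors $t^{\pm1},u^{\pm1}$ whose partial products lie in $\Sigma$. The translation by $\pm q$ is obtained by dilating by $q^{-1}$ in this way, translating by $\pm1$, and undoing the dilations. All partial products of this word lie in a compact subset of $G$ which is independent of $q$. Likewise, each $c\in A$ with $|c|\le e^L$ is a sum of elements of $\pm\Sigma$ whose partial sums are bounded by $e^L$.

We conclude that there is a compact set $K\subset G$ with the following property. If $x\in O$, $\gamma\in\Gamma$ and $\gamma x\in O$, then $\gamma=s_n\cdots s_1$, where each $s_i$ is one of the three generators or its inverse, and where all the points $s_i\cdots s_1x$ lie in $K$.

Let $E\subset\Gamma$ be a finite set containing $1$, such that each point of $K$ is mapped into $O$ by some element of $E$. Inserting elements of $E$ between the letters $s_i$ shows that the pseudo-group induced on $O$ is generated by the restrictions of the finitely many elements $e'se^{-1}$, where $e,e'\in E$ and $s$ is a generator or its inverse. These elements are defined on all of $G$. So the pseudo-group is compactly generated.

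\subsection{Non-realizability}

Suppose that this pseudo-group is equivalent to the holonomy pseudo-group of a foliation on a closed manifold. The foliation is then defined by local submersions to $G$ which differ by elements of $\Gamma$. So it is a Lie foliation, and its holonomy group is conjugate to a subgroup of $\Gamma$.

Here $\gab$ is a line, and the primitive weight is the logarithm of the ratio. By Theorem~\ref{Necessary}, the holonomy group contains an element whose ratio is algebraic and different from $1$. There is no such element in $\Gamma$. This contradiction completes the proof of Theorem~\ref{Haefliger}. \qed

\end{document}
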